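\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddbar}{\partial\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}

\title{From division to approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the algebra $H^\infty$ of bounded holomorphic functions on the disk does not have the bounded approximation property. In terms of division, a problem with finite-dimensional target can have a solution of norm one while all its solutions of finite rank are very large. The obstruction is a new estimate for the mixed second derivative of a positive pluriharmonic function, applied to two random walks with the same Brownian limit. The same estimate gives a Paley-type inequality on the bidisk.
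\end{abstract}

\maketitle

\section*{Introduction}

A division problem asks for a holomorphic solution of $\gamma f=g$ with bounds, where $\gamma\colon V\to W$ is a surjective morphism of holomorphic vector bundles. In $L^2$ norms, the theory founded by Skoda \cite{Skoda} is now very precise. Albesiano \cite{Albesiano} proved a division theorem for bounded $\gamma$, with a constant proportional to the rank of $V$, and derived $L^2$ extension from it. Takakura \cite{Takakura} then found a sharp division theorem, and both he and Li, Meng, Ning and Zhou \cite{LMNZ} obtained optimal extension from division. In sup norms the model statement is Carleson's corona theorem on the disk $\D$ \cite{Carleson}. Pan, Wang and Yu \cite{PWY} have shown that it fails on the ball and the polydisk in every dimension at least two.

This paper concerns the role of the rank in sup-norm division on $\D$. Let $V$ be a Banach space, let $W$ be finite-dimensional, and let $\gamma$ be constant. If $\gamma f=g$ is solvable, is there a solution of comparable size with values in a finite-dimensional subspace of $V$? In $L^2$ norms there is: take a Fej\'er mean of $f$ and correct the small error with a linear right inverse of $\gamma$. In sup norms the question contains a classical problem about $H^\infty=H^\infty(\D)$.

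\begin{definition*}
A Banach space has the \emph{bounded approximation property} if there is $\lambda<\infty$ such that, for every finite-dimensional subspace $E$, some operator $T$ of finite rank is the identity on $E$ and has $\|T\|\le\lambda$. It has the \emph{uniform approximation property} if, moreover, the rank of $T$ can be bounded in terms of $\dim E$.
\end{definition*}

\begin{maintheorem}\label{thm:A}
There is $c>0$ with the following property. For every $k\ge1$, the space $H^\infty$ has a subspace $E$ of dimension at most $k^2$ such that every finite-rank operator $T$ on $H^\infty$ with $T|_E=\mathrm{id}$ satisfies
\[
\|T\|\ge c\sqrt k .
\]
In particular, $H^\infty$ does not have the bounded approximation property.
\end{maintheorem}

To read this as a statement on division, let $\gamma\colon (H^\infty)^*\to E^*$ be restriction, let $f(z)$ be evaluation at $z$, and put $g=\gamma f$. Then $\|f\|\equiv1$. A bounded solution $\tilde f$ with values in a finite-dimensional subspace defines a finite-rank operator $(Th)(z)=\tilde f(z)(h)$ that fixes $E$. Hence $\sup\|\tilde f\|\ge c\sqrt k$.

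The approximation problem for $H^\infty$ goes back to the 1970s \cite{Pelczynski,LT}, and the closest earlier results are positive. The disk algebra has a basis \cite{Bochkarev}. Jones \cite{Jones} proved the uniform approximation property for $H^1$. Bourgain and Reinov \cite{BR} showed that $H^\infty$ has the approximation properties of order $p>1$, and the usual one ``up to a logarithm''. Theorem~\ref{thm:A} answers the bounded and the metric forms of the problem in the negative. It does not decide the form in which no bound is imposed on the approximating operators (see Remark~\ref{rmk:scope}).

We deduce Theorem~\ref{thm:A} from an obstruction to division, which is most easily stated on tori. Call $\nu\in\Z^n$ \emph{positive} if its last nonzero entry is positive. Let $A_n\subset C(\T^n)$ be the algebra of functions whose spectrum consists of $0$ and positive vectors. A continuous map $\Psi$ from $\T^n$ to a Banach space is \emph{analytic} if $\ell\circ\Psi\in A_n$ for every bounded linear functional $\ell$. Such maps are Hardy martingales in the sense of Garling \cite{Garling,Muller}. We write $\E$ for the Haar integral.

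By \emph{$L$ consecutive walks of length $d$} we mean the analytic maps
\[
F^l=\sum_{(l-1)d<j\le ld}a_j\,\zeta_j\colon\ \T^{Ld}\to\C^k,\qquad l=1,\dots,L,
\]
where each \emph{step} $a_j$ is a continuous $\C^k$-valued function of $\zeta_1,\dots,\zeta_{j-1}$. Functionals act on $\C^k$-valued functions componentwise.

\begin{maintheorem}\label{thm:B}
Let $G^1,\dots,G^L$ be consecutive walks of length $d$ on $\T^n$, with steps $b_i$. Let $F^1,\dots,F^L$ be consecutive walks of length $d'$ on $\T^{n'}$, with steps $a_j$. Assume that, for all $i,j,l$ and all $\zeta\in\T^n$, $\zeta'\in\T^{n'}$,
\[
|\langle a_j(\zeta'),b_i(\zeta)\rangle|\le\frac{\eps}{\sqrt{dd'}}
\qquad\text{and}\qquad
|\langle F^l(\zeta'),G^l(\zeta)\rangle|\le K .
\]
Then every analytic map $\Psi\colon\T^n\to A_{n'}^*$ satisfies
\[
\Big|\frac1L\sum_{l=1}^L\E\langle\Psi(F^l),G^l\rangle\Big|\le\Big(96\,\eps+\frac{2K}{\sqrt L}\Big)\,\E\|\Psi\| .
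\]
\end{maintheorem}

Thus, if the steps of $F$ and $G$ are almost orthogonal, the equations $\Psi(F^l)=G^l$ have no small solution. What matters is that the bound does not depend on $d$ and $d'$. We shall let $F$ and $G$ step along two mutually unbiased bases of $\C^k$, so that $\eps=k^{-1/2}$. Both walks tend to the same Brownian motion as the steps shrink. A solution with values in a fixed finite-dimensional space sees only this limit, and so can be carried from one walk to the other. This argument occupies Section~\ref{sec:approx}, and Theorem~\ref{thm:B} is proved in Section~\ref{sec:obstruction}.

The uniform approximation property passes to dual spaces \cite{Heinrich} and to complemented subspaces. Now $L^1/H^1_0$ is complemented in the dual of the disk algebra, and its own dual is $H^\infty$. Also, $H^\infty$ is complemented in $H^\infty(\Omega)$ whenever $\D$ is a holomorphic retract of $\Omega$, which is the case for every bounded convex domain \cite{Lempert}. So Theorem~\ref{thm:A} has the following consequences.

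\begin{maincorollary}\label{cor:C}
Neither the disk algebra nor $L^1/H^1_0$ has the uniform approximation property. If $\Omega\subset\C^n$ is a bounded convex domain, for instance the ball or the polydisk, then $H^\infty(\Omega)$ does not have the bounded approximation property.
\end{maincorollary}

The estimate behind Theorem~\ref{thm:B} also says something about functions of two variables, which we record in Section~\ref{sec:paley}.

\begin{maincorollary}\label{cor:D}
Let $H=\sum c_{a,b}z^aw^b$ be holomorphic on $\D^2$ with positive real part. Then the matrix $\big(|c_{2^i,2^j}|\big)_{i,j\ge0}$ acts on $\ell^2$ with norm at most $C\Re H(0)$, where $C$ is an absolute constant.
\end{maincorollary}

Several ingredients below are classical. The passage between $\T^n$ and the circle by Riesz products goes back to Meyer \cite{Meyer}. The computation leading to \eqref{eq:first} is a form of Uchiyama's lemma \cite[Appendix 3]{Nikolski}. Nested projections like those of Section~\ref{sec:complex} appear in dilation theory and in Fournier's work on Paley's theorem \cite{Fournier}.

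\section{From division to approximation}\label{sec:approx}

Fix $k$, and put $L=k$. Let $N$ range over the powers of $2$, and write $d=Nk$ and $n=kd$. Let $e_1,\dots,e_k$ be the standard basis of $\C^k$ and $\tilde e_1,\dots,\tilde e_k$ the Fourier basis, so that $|\langle e_a,\tilde e_b\rangle|=k^{-1/2}$. Extend both sequences periodically. For $t\in[0,k]$ with $tN\in\Z$, set
\[
S_N(t)=\frac1{\sqrt d}\sum_{j\le td}\zeta_je_j,\qquad
\tilde S_N(t)=\frac1{\sqrt d}\sum_{j\le td}\zeta_j\tilde e_j .
\]
Let $B$ be complex Brownian motion in $\C^k$, with $\E|B(t)|^2=t$. Write $S_N^l$, $\tilde S_N^l$ and $B^l$ for the increments over $[l-1,l]$.

Let $\Theta$ be a continuous function, of polynomial growth, of the values of a path at finitely many dyadic times. The central limit theorem and Khintchine's inequality give
\begin{equation}\label{eq:clt}
\lim_{N\to\infty}\E\,\Theta(S_N)=\E\,\Theta(B)=\lim_{N\to\infty}\E\,\Theta(\tilde S_N).
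\end{equation}

The mechanism is already visible for linear solutions. Suppose that $\gamma\colon Y\to\C^k$ is a linear map on a finite-dimensional normed space, with a linear right inverse $M$. Then $MS_N^1$ solves $\gamma\Phi=S_N^1$, and $M\tilde S_N^1$ solves $\gamma\Psi=\tilde S_N^1$. By \eqref{eq:clt}, the two solutions have asymptotically the same mean norm. A general solution is not linear, but in the limit it is a stochastic integral, and this is enough.

\begin{lemma}\label{lem:change}
Let $Y$ be a finite-dimensional normed space, let $\gamma_1,\dots,\gamma_k\colon Y\to\C^k$ be linear, and let $\lambda>0$. Suppose that for every $N$ there is an analytic map $\Phi_N\colon\T^n\to Y$ such that $\|\Phi_N\|\le\lambda$, and that
\[
\limsup_{N\to\infty}\|\gamma_l\Phi_N-S_N^l\|_{L^2}\le\tfrac18\qquad(1\le l\le k).
\]
Then for some $N$ there is an analytic map $\Psi\colon\T^n\to Y$ with
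\[
\E\|\Psi\|\le2\lambda,\qquad \|\gamma_l\Psi-\tilde S_N^l\|_{L^2}\le\tfrac14\qquad(1\le l\le k).
\]
\end{lemma}

\begin{proof}
By a \emph{polynomial} we mean a polynomial in the coordinates of a path at finitely many dyadic times, and in their conjugates. The polynomials form a space of countable dimension, and their values on $B$ are dense in $L^1$ and $L^2$ of Wiener space. Along a subsequence, the limit
\[
\Lambda(P)=\lim\E\big[\Phi_N\,P(S_N)\big]\in Y
\]
exists for every polynomial $P$. By \eqref{eq:clt}, $\|\Lambda(P)\|\le\lambda\,\E|P(B)|$. As $Y$ is finite-dimensional, there is a $Y$-valued random variable $\Phi$ on Wiener space with $\|\Phi\|\le\lambda$ almost surely and $\Lambda(P)=\E[\Phi\,P(B)]$. Testing against $\C^k$-valued polynomials and using \eqref{eq:clt} again, we get
\[
\|\gamma_l\Phi-B^l\|_{L^2}\le\tfrac18 .
\]

Call a polynomial \emph{elementary} if it has the form
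\[
P(B)=Q(B)\,\langle B(t')-B(t),e_a\rangle ,
\]
where $t<t'$ and $Q$ involves only times up to $t$. For such $P$ and large $N$, both $P(S_N)$ and $P(\tilde S_N)$ are trigonometric polynomials with positive spectrum. Since $\Phi_N$ is analytic, $\E[\Phi_NP(S_N)]=0$. Hence $\E[\Phi\,P(B)]=0$.

Let $\mathcal V$ be the closed span in $L^2$ of the variables $P(B)$ with $P$ elementary. It\^o's representation theorem \cite[Chapter V, \S3]{RY} says that every square integrable function of $B$ is a constant plus a stochastic integral against $B$ and $\bar B$. In other words, $L^2=\C\oplus\mathcal V\oplus\overline{\mathcal V}$. We have shown that the coordinates of $\Phi$ are orthogonal to $\overline{\mathcal V}$. So $\Phi$ is an $L^2$ limit of finite sums $P_0(B)=y_0+\sum y_iP_i(B)$, with $y_i\in Y$ and $P_i$ elementary. Choose one with
\[
\E\|P_0(B)\|<2\lambda,\qquad \|\gamma_lP_0(B)-B^l\|_{L^2}<\tfrac14\qquad(1\le l\le k).
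\]
The map $\Psi=P_0(\tilde S_N)$ is analytic. By \eqref{eq:clt}, it has the required properties when $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\cZ$ be the space of bounded sequences $(h_N)$ in $H^\infty$, with the sup norm. By a theorem of Wojtaszczyk \cite{Wojtaszczyk}, $\cZ$ is isomorphic to $H^\infty$. It therefore suffices to prove the theorem for $\cZ$.

\emph{Bounded walks.} Fix a continuous function $\theta\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,8]$ and $0$ on $[9,\infty)$. Define $F_N^l$ by starting at $0$ and, for $(l-1)d<j\le ld$, moving from the current position $v$ to
\[
v+d^{-1/2}\,\theta(|v|)\,\zeta_je_j .
\]
The steps of $F_N^l$ agree with those of $S_N^l$ unless some partial sum of $S_N^l$ has norm greater than $8$. By Doob's inequality this has probability at most $1/64$. Since martingale differences are orthogonal,
\begin{equation}\label{eq:walks}
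|F_N^l|\le10,\qquad \|F_N^l\|_{L^2}\le1,\qquad \|F_N^l-S_N^l\|_{L^2}\le\tfrac18 .
\end{equation}
Define $G_N^l$ in the same way from the basis $\tilde e_j$. Then \eqref{eq:walks} holds for $G_N^l$ and $\tilde S_N^l$. For all $N$ and $N'$, the walks $G_N^l$ and $F_{N'}^l$ satisfy the hypotheses of Theorem~\ref{thm:B} with $\eps=k^{-1/2}$, $K=100$ and $L=k$. The constant in its conclusion is then $296\,k^{-1/2}$.

\emph{Passage to the disk.} Let $K_M$ be the Fej\'er kernel with spectrum $[-M,M]$, and put
\[
\kappa(\zeta,z)=\prod_{j=1}^nK_M\big(\bar\zeta_j\,z^{(2M+1)^{j-1}}\big),\qquad \zeta\in\T^n,\ z\in\T .
\]
The map $\nu\mapsto\sum_j\nu_j(2M+1)^{j-1}$ is injective on $[-M,M]^n\cap\Z^n$ and preserves signs there. So $\kappa\ge0$ has integral $1$ in each of $\zeta$ and $z$, and integration against $\kappa$ defines contractions
\[
J_N\colon A_n\to H^\infty,\qquad R_N\colon H^\infty\to A_n .
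\]
The composition $R_NJ_N$ is convolution with $K_M*K_M$ in each variable. We choose $M=M(N)$ so large that $|R_NJ_NF_N^l-F_N^l|\le1/N$ for all $l$. Put
\[
f^l=(J_NF_N^l)_N\in\cZ^k ,
\]
and let $E\subset\cZ$ be the span of the $k^2$ components of $f^1,\dots,f^k$.

\emph{Solutions of finite rank.} Let $T$ be a finite-rank operator on $\cZ$ with $T|_E=\mathrm{id}$, and let $\lambda=\|T\|$. The space $Y=T^*\cZ^*$ is finite-dimensional. Define $\gamma_l\colon Y\to\C^k$ and $\Phi_N\colon\T^n\to Y$ by
\[
\gamma_l(y)=y(f^l),\qquad \Phi_N(\zeta)(h)=\big(R_N(Th)_N\big)(\zeta)\quad(h\in\cZ).
\]
Then $\Phi_N$ is analytic, $\|\Phi_N\|\le\lambda$, and $\gamma_l\Phi_N=R_NJ_NF_N^l$. By \eqref{eq:walks}, Lemma~\ref{lem:change} applies. Fix the integer $N$ and the map $\Psi$ that it provides. For every $l$,
\begin{equation}\label{eq:corr}
\Re\E\langle\gamma_l\Psi,G_N^l\rangle\ge\Re\E\langle\tilde S_N^l,G_N^l\rangle-\tfrac14\ge1-\tfrac18-\tfrac14>\tfrac12 .
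\end{equation}

\emph{Conclusion.} The space $\cZ$ is the dual of $\cZ_*=\ell^1(L^1/H^1_0)$, and $Y\subset(\cZ_*)^{**}$. By the principle of local reflexivity \cite{JRZ}, there is a linear map $\iota\colon Y\to\cZ_*$ of norm at most $2$ such that $\iota y$ and $y$ agree on $E$ for every $y\in Y$. Write $\iota\Psi=(\psi_{N'})_{N'}$, and regard the values of $\psi_{N'}$ as functionals on $H^\infty$. The maps $\Psi_{N'}=\psi_{N'}\circ J_{N'}$ are analytic with values in $A_{n'}^*$, where $n'=k^2N'$. They satisfy
\[
\sum_{N'}\E\|\Psi_{N'}\|\le4\lambda,\qquad \sum_{N'}\Psi_{N'}(F_{N'}^l)=\gamma_l\Psi .
\]
Apply Theorem~\ref{thm:B} to each $\Psi_{N'}$ and sum over $N'$. With \eqref{eq:corr}, this gives $\frac12\le296\,k^{-1/2}\cdot4\lambda$. Hence $\lambda\ge\sqrt k/2368$.
\end{proof}

\begin{remark}\label{rmk:scope}
The finite rank of $T$ is used only to place all the maps $\Phi_N$ in one finite-dimensional space. For the identity operator, $\Phi_N$ is evaluation in the $N$-th coordinate, and no such space exists.

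On the other hand, the norm of $T$ enters the final inequality, so the argument says nothing about unbounded nets of finite-rank operators. If $H^\infty$ has the approximation property in that weaker sense, then it is a dual space with the approximation property and without the bounded one.
\end{remark}

\section{An obstruction to bounded division (proof of Theorem~\ref{thm:B})}\label{sec:obstruction}

We shall represent $\Psi$ by a measure on $\T^n\times\T^{n'}$. We first estimate positive measures, and then reduce the general case to them by choosing good blocks.

\subsection{The mixed derivative of a positive function}

Let $X_i=\T^{i-1}\times\D$, and let $X$ be the disjoint union of $X_1,\dots,X_n$. Give $X_i$ the probability measure $dx$ that is the product of Haar measure and
\[
d\tau(z)=\frac2\pi\log\frac1{|z|}\,dA(z).
\]
For $x=(\zeta_1,\dots,\zeta_{i-1},z)\in X_i$, let $P_x$ be the probability measure on $\T^n$ under which the first $i-1$ variables are fixed, the $i$-th has the harmonic measure of $z$, and the others are uniform and independent. Extend a smooth function $h$ from $\T^n$ to $X$ by $h(x)=\int h\,dP_x$. This extension is harmonic in $z$. On $X$, the symbols $\partial$ and $\bar\partial$ denote derivatives in $z$ and $\bar z$.

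Suppose that $h$ is smooth and vector-valued, and that $\Gamma$ is smooth near the convex hull of its range. Green's formula in each disk gives a telescoping sum, whence
\begin{equation}\label{eq:green}
\int_X\ddbar\big[\Gamma(h(x))\big]\,dx=\E\,\Gamma(h)-\Gamma(\E h).
\end{equation}
A \emph{weight} on $X$ is a function $p\ge0$ that depends only on $i$ and $|z|$ and has $\int_Xp^2\,dx=1$. For a weight,
\begin{equation}\label{eq:weight}
\int_Xp(x)^2h(x)\,dx=\E h .
\end{equation}
Define $X'$, with points $y$, in the same way from $\T^{n'}$. Functions on $\T^n\times\T^{n'}$ are extended in both variables. When $n=n'=1$, the space $X\times X'$ is the bidisk.

\begin{proposition}\label{prop:key}
Let $m>0$ be a smooth function on $\T^n\times\T^{n'}$ such that $\partial_x\partial_ym=0$ on $X\times X'$. Then, for all weights $p$ on $X$ and $q$ on $X'$,
\[
\int_X\int_{X'}|\partial_x\bar\partial_ym|\,p(x)\,q(y)\,dy\,dx\le48\,\E m .
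\]
\end{proposition}

\begin{proof}
Put
\[
c=\partial_x\bar\partial_ym,\qquad \alpha=\frac{\partial_xm}{m},\qquad \beta=\frac{\partial_ym}{m}.
\]
Since $m$ is real, the hypothesis and $|c|$ are symmetric in $x$ and $y$. It is therefore enough to bound by $24\,\E m$ the integral over the set
\[
\Omega=\{q|\alpha|\le p|\beta|\}.
\]
We use two auxiliary functions on $X\times X'$:
\begin{align*}
\Sigma(x,y)&=\int\sqrt{m(x,y)\,m(x,\zeta')}\;|\alpha(x,\zeta')|^2\,dP_y(\zeta'),\\
J(x,y)&=\int\sqrt{m(x,y)\,m(x,\zeta')}\;|\alpha(x,\zeta')-\alpha(x,y)|^2\,dP_y(\zeta').
\end{align*}
As $\int\sqrt{m(x,\zeta')}\,dP_y\le\sqrt{m(x,y)}$, we have
\begin{equation}\label{eq:sigma}
\Sigma\le2J+2m|\alpha|^2 .
\end{equation}

\emph{An estimate in $y$.} Fix $x$, and let $h=\overline{\partial_xm(x,\cdot)}$. By hypothesis, $h$ is holomorphic on each disk of $X'$. Moreover $|h|=m|\alpha|$ and $|\partial h|=|c|$. Let $U$ be the extension to $X'$ of the function $|h|^2m^{-3/2}$ on $\T^{n'}$, so that $\Sigma=\sqrt m\,U$. For $\delta>0$, put
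\[
\psi=\tfrac12\log m+\log(U+\delta),\qquad \omega=\frac{\partial U}{U+\delta}.
\]
Because $m$ and $U$ are harmonic, $\partial\psi=\frac12\beta+\omega$ and $-\ddbar\psi=\frac12|\beta|^2+|\omega|^2$. Hence
\begin{align*}
\ddbar\big(|h|^2e^{-\psi}\big)
&=e^{-\psi}\Big(\big|\partial h-\tfrac12h\beta-h\omega\big|^2+\tfrac12|h\beta|^2+|h\omega|^2\Big)\\
&\ge\tfrac15\,e^{-\psi}\big(|\partial h|^2+|h\beta|^2\big).
\end{align*}
Indeed, $|\partial h|^2$ is at most $\frac52$ times the bracket in the first line, by the Cauchy--Schwarz inequality, and $|h\beta|^2$ is at most twice that bracket.

The function $|h|^2e^{-\psi}$ is nonnegative, and on $\T^{n'}$ it is at most $m$. Apply \eqref{eq:green} and let $\delta\to0$. We obtain
\begin{equation}\label{eq:first}
\int_{X'}D(x,y)\,dy\le5\int_{\T^{n'}}m(x,\zeta')\,d\zeta',
\qquad
D:=\frac{|c|^2+m^2|\alpha|^2|\beta|^2}{\Sigma}.
\end{equation}
If $\Sigma(x,y)=0$, then $h$ vanishes on the whole disk through $y$, so $c(x,y)=0$. At such points we set $D=0$.

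\emph{An estimate in $x$.} Fix $y$ and $\zeta'$. Let $m_1=m(\cdot,y)$ and $m_2=m(\cdot,\zeta')$, and write $\alpha_i=\partial m_i/m_i$. Both functions are positive and harmonic, so
\[
\ddbar\sqrt{m_1m_2}=-\tfrac14\sqrt{m_1m_2}\;|\alpha_1-\alpha_2|^2 .
\]
By \eqref{eq:green},
\[
\int_X\sqrt{m_1m_2}\;|\alpha_1-\alpha_2|^2\,dx\le4\sqrt{\E m_1\,\E m_2}.
\]
Integrate in $\zeta'$ against $P_y$. Since $\int\E m_2\,dP_y=\E m_1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:second}
\int_XJ(x,y)\,dx\le4\int_{\T^n}m(\zeta,y)\,d\zeta .
\end{equation}

\emph{Combining the two.} We claim that
\begin{equation}\label{eq:pointwise}
pq\,|c|\le4p^2D+q^2J\qquad\text{on }\Omega .
\end{equation}
We may assume $\Sigma>0$, and then
\[
pq\,|c|\le p^2\,\frac{|c|^2}{\Sigma}+\frac{q^2\Sigma}{4}.
\]
If $m|\alpha|^2\le J$, then $\Sigma\le4J$ by \eqref{eq:sigma}, and the claim follows. Otherwise $\Sigma\le4m|\alpha|^2$, and the definition of $\Omega$ gives
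\[
\frac{q^2\Sigma}{4}\le q^2m|\alpha|^2\le p^2m|\beta|^2\le4p^2\,\frac{m^2|\alpha|^2|\beta|^2}{\Sigma}.
\]
This proves \eqref{eq:pointwise}. Now integrate it, using \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:weight}. The result is at most $(20+4)\,\E m$.
\end{proof}

\subsection{Positive measures}

We return to the notation of Theorem~\ref{thm:B}, and put
\[
\phi_l(\zeta,\zeta')=\langle F^l(\zeta'),G^l(\zeta)\rangle=\sum_{i,j}\langle a_j,b_i\rangle\,\bar\zeta_i\,\zeta'_j ,
\]
where $i$ and $j$ run over the $l$-th blocks.

For $0\le s\le n$, let $C_s\subset C(\T^n)$ be the algebra of functions of $\zeta_1,\dots,\zeta_s$. Let $\cI_s\subset C(\T^n)$ consist of the functions whose spectrum contains only positive vectors with last nonzero entry at an index greater than $s$. Then $C_s+\cI_s$ is an algebra, and $\cI_s$ is an ideal in it. As $s$ increases, the algebras increase and the ideals decrease.

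\begin{lemma}\label{lem:positive}
Let $s=(l-1)d$, and let $\rho$ be a positive measure on $\T^n\times\T^{n'}$. Suppose that $\int f(\zeta)g(\zeta')\,d\rho=0$ for all $f\in\cI_s$ and $g\in A_{n'}$. Then
\[
\Big|\int\phi_l\,d\rho\Big|\le48\,\eps\,\|\rho\| .
\]
\end{lemma}

\begin{proof}
The hypothesis is the vanishing of certain Fourier coefficients. It survives convolution with a Fej\'er kernel and addition of a small constant. As $\phi_l$ is continuous, we may assume that $\rho$ has a density $m$ which is a strictly positive trigonometric polynomial.

Freeze $\zeta_1,\dots,\zeta_s$, and regard $m$ as a function of the remaining variables. Since $m$ is real, it contains no monomial $\zeta^\nu\zeta'^{\nu'}$ with $\nu$ and $\nu'$ both positive. This says that $\partial_x\partial_ym=0$.

The function $\langle a_j,b_i\rangle$ depends only on the variables preceding $\zeta_i$ and $\zeta_j'$. Hence
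\[
\E\big[\langle a_j,b_i\rangle\,\bar\zeta_i\zeta_j'\,m\big]=\E\big[\langle a_j,b_i\rangle\,(\partial_x\bar\partial_ym)(x_i,y_j)\big],
\]
where $x_i$ and $y_j$ are the centers of the disks in $X_i$ and $X'_j$ determined by those variables. By the mean value property, the modulus of the right side is at most
\[
\frac{\eps}{\sqrt{dd'}}\int_{X_i}\int_{X'_j}|\partial_x\bar\partial_ym|\,dy\,dx .
\]
Sum over $i$ and $j$. Apply Proposition~\ref{prop:key} with $p=d^{-1/2}$ and $q=d'^{-1/2}$ on the $l$-th blocks, and $p=q=0$ elsewhere. Finally, integrate over the frozen variables.
\end{proof}

\subsection{Complex measures}\label{sec:complex}

Let $\Psi$ be as in Theorem~\ref{thm:B}. The functional
\[
\phi\mapsto\E\big[\Psi(\zeta)\big(\phi(\zeta,\cdot)\big)\big]
\]
on $C(\T^n,A_{n'})\subset C(\T^n\times\T^{n'})$ has norm at most $\E\|\Psi\|$. By the Hahn--Banach theorem it is given by a measure $\mu$ with $\|\mu\|\le\E\|\Psi\|$. We have $\int\phi_l\,d\mu=\E\langle\Psi(F^l),G^l\rangle$. Because $\Psi$ is analytic, $\int fg\,d\mu=0$ for $f\in\cI_0$ and $g\in A_{n'}$. After normalizing, we may assume $\|\mu\|=1$, and we must show that
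\begin{equation}\label{eq:goal}
\Big|\frac1L\sum_{l=1}^L\int\phi_l\,d\mu\Big|\le96\,\eps+\frac{2K}{\sqrt L}.
\end{equation}

Write $d\mu=\bar\eta\,d|\mu|$ with $|\eta|=1$, and work in the Hilbert space $L^2(|\mu|)$. For $0\le l\le L$, define closed subspaces
\begin{align*}
\cM_l&=\overline{\operatorname{span}}\,\{fg: f\in\cI_{ld},\ g\in A_{n'}\},\\
\cL_l&=\overline{\operatorname{span}}\,\{fg: f\in C_{ld}+\cI_{ld},\ g\in A_{n'}\}.
\end{align*}
They form a nest
\[
\cM_L\subset\dots\subset\cM_0\subset\cL_0\subset\dots\subset\cL_L ,
\]
with $1\in\cL_0$ and $\eta\perp\cM_0$. Using orthogonal projections, put
\[
\xi_l=1-P_{\cM_l}1,\qquad \eta_l=P_{\cL_l}\eta .
\]
Both vectors lie in $\cL_l\ominus\cM_l$ and have norm at most $1$. Their increments in $l$ are orthogonal, so
\begin{equation}\label{eq:increments}
\sum_{l=1}^L\|\xi_l-\xi_{l-1}\|^2\le1,\qquad \sum_{l=1}^L\|\eta_l-\eta_{l-1}\|^2\le1 .
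\end{equation}

The function $\phi_l$ is a finite sum of products $fg$ with $f\in C_{ld}$ and $g\in A_{n'}$. Multiplication by $\phi_l$ therefore preserves both $\cL_l$ and $\cM_l$. It follows that
\[
\int\phi_l\,d\mu=\langle\phi_l,\eta\rangle=\langle\phi_l,\eta_l\rangle=\langle\phi_l\xi_l,\eta_l\rangle .
\]
Since $|\phi_l|\le K$, we deduce
\begin{equation}\label{eq:shift}
\Big|\int\phi_l\,d\mu-\langle\phi_l\xi_{l-1},\eta_{l-1}\rangle\Big|\le K\big(\|\xi_l-\xi_{l-1}\|+\|\eta_l-\eta_{l-1}\|\big).
\end{equation}

Now let $\chi\in\cL_{l-1}\ominus\cM_{l-1}$. For $f\in\cI_{(l-1)d}$ and $g\in A_{n'}$, the product $fg\chi$ belongs to $\cM_{l-1}$, and so is orthogonal to $\chi$. Thus the positive measure $|\chi|^2|\mu|$ satisfies the hypothesis of Lemma~\ref{lem:positive}, and
\[
|\langle\phi_l\chi,\chi\rangle|\le48\,\eps\,\|\chi\|^2 .
\]
Polarization gives $|\langle\phi_l\xi_{l-1},\eta_{l-1}\rangle|\le96\,\eps$. Insert this in \eqref{eq:shift}, average over $l$, and use \eqref{eq:increments} with the Cauchy--Schwarz inequality. We obtain \eqref{eq:goal}, and Theorem~\ref{thm:B} is proved. \qed

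\section{A Paley-type inequality on the bidisk (proof of Corollary~\ref{cor:D})}\label{sec:paley}

For $r<1$, the function $m(z,w)=\Re H(rz,r\bar w)$ satisfies the hypotheses of Proposition~\ref{prop:key} with $n=n'=1$. Letting $r\to1$ and using Fatou's lemma, we find that for all weights $p,q$ on $\D$,
\begin{equation}\label{eq:bidisk}
\int_{\D^2}|\partial_z\partial_wH|\,p(z)\,q(w)\,d\tau(z)\,d\tau(w)\le96\Re H(0).
\end{equation}

For $i\ge0$, let $\Delta_i=\{1-2^{-i}\le|z|<1-2^{-i-1}\}$. There is an absolute constant $c_0>0$ with $\tau(\Delta_i)\ge c_04^{-i}$. If $(z,w)\in\Delta_i\times\Delta_j$, then the mean of $|\partial_z\partial_wH|$ over the torus through $(z,w)$ is at least
\[
2^{i+j}\,|c_{2^i,2^j}|\,|z|^{2^i-1}|w|^{2^j-1}\ge e^{-2}\,2^{i+j}\,|c_{2^i,2^j}| .
\]
Given nonnegative unit vectors $(p_i)$ and $(q_j)$ in $\ell^2$, take $p=p_i\,\tau(\Delta_i)^{-1/2}$ on $\Delta_i$ and $q=q_j\,\tau(\Delta_j)^{-1/2}$ on $\Delta_j$. Then \eqref{eq:bidisk} yields
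\[
\sum_{i,j\ge0}|c_{2^i,2^j}|\,p_i\,q_j\le96\,e^2c_0^{-1}\Re H(0),
\]
as required. \qed

\end{document}
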